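\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{result}{Theorem}
\renewcommand{\theresult}{\Alph{result}}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ac}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\SL}{\mathrm{SL}}
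\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[The top-degree Liv\v{s}ic theorem]{The top-degree Liv\v{s}ic theorem for commuting automorphisms of nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Liv\v{s}ic theorem in top degree for every action of $\ZZ^d$ by ergodic automorphisms of a compact nilmanifold. A H\"older function that sums to zero over every periodic orbit is a sum of $d$ H\"older coboundaries, with an arbitrarily small loss in the exponent, and a smooth such function is a sum of smooth coboundaries. This establishes the H\"older and smooth cases of a conjecture of A. and S. Katok for these actions. The H\"older case is new even on tori, and it extends to non-algebraic Anosov actions. We also show that the $C^1$ case of the conjecture is false. For $d\geq2$ it fails in degree two for all of the above actions, and for the diagonal action on every compact irreducible quotient of $\SL(2,\RR)^d$.
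\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the conjecture of A. Katok and S. Katok \cite{KK95} on the higher cohomology of hyperbolic actions of abelian groups. Its central prediction is that Liv\v{s}ic's theorem has a counterpart in every rank: for an action of rank $d$, periodic orbits should be the only obstructions to solving the coboundary equation in degree $d$. For Anosov actions the prediction is made in three regularity classes, namely smooth, $C^1$ and H\"older. We decide all three for $\ZZ^d$-actions by ergodic automorphisms of tori and nilmanifolds. The smooth and H\"older cases of the conjecture are true, and the $C^1$ case is false.

\subsection{Historical context and problem statement}

Liv\v{s}ic \cite{Liv72} proved that a H\"older function with zero sum on each periodic orbit of a transitive Anosov diffeomorphism $a$ has the form $g\circ a-g$ with $g$ H\"older. If the function is $C^1$ or smooth, then so is $g$ \cite{Liv72,LMM86}. In higher rank, Katok and Spatzier \cite{KS94} found that $1$-cocycles over the standard Anosov actions are always cohomologous to constants, in each of the three classes. The following would contain both theorems.

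\begin{conjecture*}[Katok--Katok]
For a standard partially hyperbolic action of $\ZZ_+^d$, $\ZZ^d$ or $\RR^d$ with $d\geq2$, every smooth cocycle of degree $1\leq n\leq d-1$ is smoothly cohomologous to a constant, and every smooth $d$-cocycle with vanishing periodic data is a smooth coboundary. For a standard Anosov action, both assertions also hold in the $C^1$ and H\"older categories.
\end{conjecture*}

Katok and Katok proved the smooth case for toral automorphisms \cite{KK95,KK05}. Their treatment of the top degree extends an argument of Veech \cite{Vee86} and relies on absolutely convergent Fourier series, so it reaches neither H\"older functions nor nilmanifolds. Ram\'irez \cite{Ram13a,Ram13b} proved the smooth statement in intermediate degrees for certain Weyl chamber flows, among them the diagonal action on $\SL(2,\RR)^d/\Gamma$. He showed that the top-degree obstructions are invariant distributions, and pointed out that the step from invariant distributions to periodic orbits was missing. For nilmanifolds, Gorodnik and Spatzier \cite{GS15} proved exponential mixing and the smooth statement in degree one. We know of no earlier result on the H\"older or $C^1$ cases of the conjecture in top degree.

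The difficulty in top degree is that Liv\v{s}ic's method is unavailable. The closing lemma controls a periodic orbit along one direction of $\ZZ^d$, whereas the hypothesis involves the whole orbit, which is usually far larger.

\subsection{Statements of results}

Let $X=G/\Gamma$ be a compact nilmanifold. We say that $\alpha$ is an action of $\ZZ^d$ \emph{by ergodic automorphisms} if $\alpha(\la)$ is an ergodic automorphism of $X$ for every $\la\neq0$. Write $e_1,\dots,e_d$ for the standard basis of $\ZZ^d$. The top-degree coboundary equation is
\begin{equation}\label{cobeq}
f=\sum_{j=1}^d\bigl(g_j\circ\alpha(e_j)-g_j\bigr).
\end{equation}

\begin{theorem}\label{one}
Let $\alpha$ be an action of $\ZZ^d$, $d\geq 1$, by ergodic automorphisms of a compact nilmanifold $X$. Let $f\in C^s(X)$ be real-valued, where $0<s\leq\infty$. The following are equivalent.
\begin{enumerate}
\item The sum of $f$ over every finite orbit of $\alpha$ is zero.
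\item The function $f$ has mean zero, and its asymptotic variance $\sum_{\la\in\ZZ^d}\int_X f\cdot(f\circ\alpha(\la))$ is zero.
\item Equation \eqref{cobeq} has a solution with $g_1,\dots,g_d\in C^t(X)$ for all $t<s$.
\end{enumerate}
The solution can be chosen linearly in $f$, with $\norm{g_j}_{C^t}\leq C_{s,t}\norm{f}_{C^s}$ for $0<t<s<\infty$.
\end{theorem}

\begin{remark*}
The action need not be Anosov, irreducible or semisimple. The intermediate cohomology is a by-product of the proof (Proposition \ref{intermediate}), so the smooth and H\"older cases of the conjecture hold in full for these actions. On tori, Cohen and Conze \cite{CC13} characterized zero variance by the existence of a continuous solution of \eqref{cobeq}, under a decay condition that makes the Fourier series of $f$ converge absolutely.
\end{remark*}

H\"older regularity is preserved by conjugacies between Anosov systems. Theorem \ref{one} therefore applies beyond the algebraic setting.

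\begin{theorem}\label{two}
Let $\ZZ^d$ act by $C^1$ diffeomorphisms of a compact nilmanifold. Suppose that some element is Anosov and that every non-zero element is topologically transitive. Then \eqref{cobeq} has a H\"older solution for every H\"older function $f$ that sums to zero over each finite orbit.
\end{theorem}

Our last result disproves the remaining case of the conjecture. As in the theorems of Liv\v{s}ic and Katok--Spatzier, the $C^1$ case asks for a $C^1$ primitive of a $C^1$ cocycle.

\begin{theorem}\label{three}
Let $d\geq2$, and let $\alpha$ be either
\begin{itemize}
\item an action of $\ZZ^d$ by ergodic automorphisms of a compact nilmanifold of positive dimension, or
\item the action of a maximal connected split torus $A\cong\RR^d$ on $G/\Gamma$, where $G$ is connected and semisimple with finite center and no compact factors, and $\Gamma$ is an irreducible cocompact lattice.
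\end{itemize}
Then there is a $C^1$ cocycle of degree two that is a $C^1$-limit of smooth coboundaries, but is not cohomologous to a constant by any $C^1$ cochain.
\end{theorem}

\begin{remark*}
For $d=2$ this cocycle has vanishing periodic data, so the $C^1$ Liv\v{s}ic property fails. For $d\geq3$ the intermediate $C^1$ cohomology fails to trivialize. The examples include Cartan actions of $\ZZ^2$ on the $3$-torus and, for cocompact $\Gamma$, the Anosov actions studied in \cite{Ram13a}.
\end{remark*}

\subsection{A note on the cases not treated}

We do not consider non-invertible actions, and we do not prove the Liv\v{s}ic property for Weyl chamber flows. Theorem \ref{B} below holds on any compact homogeneous space. Our analysis of periodic orbits, however, rests on the equidistribution theorem of Green and Tao \cite{GT12}, which is special to nilmanifolds.

\subsection{Definitions}\label{definitions}

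Let $X=G/\Gamma$, where $G$ is a connected Lie group and $\Gamma$ is a cocompact lattice. Integrals over $X$ are taken with respect to the invariant probability measure. An \emph{affine action} of $\Ac=\ZZ^d$ is an action by compositions of automorphisms and left translations. An affine action of $\Ac=\RR^d$ will mean the action of $\exp\aaa$ by left translations, where $\aaa\cong\RR^d$ is an abelian subalgebra of the Lie algebra $\g$. Put
\[
U^\la f=f\circ\alpha(\la),\qquad U_j=U^{e_j}.
\]
The action is \emph{exponentially mixing} if for each $\theta\in(0,1)$ there are $C,c>0$ such that
\begin{equation}\label{mixing}
\Bigl|\int U^\la f\cdot\varphi-\int f\int\varphi\Bigr|\leq Ce^{-c|\la|}\norm{f}_{C^\theta}\norm{\varphi}_{C^\theta}.
\end{equation}

Let $D_j$ be $U_j-1$ if $\Ac=\ZZ^d$, and the derivative along $e_j$ if $\Ac=\RR^d$. An \emph{$n$-cochain} is an antisymmetric family of functions $\omega_{j_1\dots j_n}$ on $X$, with $1\leq j_i\leq d$. Its \emph{coboundary} is
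\[
(\di\omega)_{j_0\dots j_n}=\sum_{i=0}^n(-1)^iD_{j_i}\,\omega_{j_0\dots\widehat{j_i}\dots j_n},
\]
and $\omega$ is a \emph{cocycle} if $\di\omega=0$. Two cocycles are \emph{cohomologous} if they differ by a coboundary. For $\RR^d$ this is the complex of forms along the orbits. For $\ZZ^d$ it is the Koszul complex, which computes the group cohomology. A $d$-cochain is a single function, and for $\ZZ^d$ it is a coboundary exactly when \eqref{cobeq} can be solved.

\section{Main results}

If a $\ZZ^d$-action is exponentially mixing and $f$ is a H\"older function of mean zero, then
\[
\Pi f=\sum_{\la\in\ZZ^d}U^\la f
\]
converges to an invariant distribution. We split Theorem \ref{one} into two statements about $\Pi f$. The first is the heart of the paper.

\begin{result}[Periodic data]\label{A}
Let $\ZZ^d$ act by ergodic automorphisms of a compact nilmanifold. If a H\"older function $f$ sums to zero over the orbit of every rational point, then $\int f=0$ and $\Pi f=0$.
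\end{result}

\begin{remark*}
We compare $\Pi f$ with its analogue on a finite invariant set of points with denominator $q$, where it vanishes by hypothesis. The action on this set is through a group of units modulo $q$, and every residue class in that group that has a representative of small height may contribute. As in \cite{Vee86,KK95}, a theorem of Chevalley's type removes the unwanted classes one at a time. For a H\"older function the contribution of a class decays only like a small power of its height, and we must bound the number of such classes uniformly in $q$. We do so by constructing moduli for which the group of units is very small. Such moduli were used by Rohrlich \cite{Roh89} in his work on non-vanishing of $L$-functions.
\end{remark*}

\begin{result}[Solution operators]\label{B}
For an exponentially mixing affine action of $\ZZ^d$, $d\geq1$, there are a pseudodifferential operator $B$ of order zero and linear operators $R_1,\dots,R_d$ such that
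\[
f=\sum_{j=1}^d(U_j-1)R_jf+B\,\Pi f
\]
for every H\"older function $f$ of mean zero. Moreover $\norm{R_jf}_{C^t}\leq C_{s,t}\norm{f}_{C^s}$ whenever $0<t<s$.
\end{result}

\begin{remark*}
The microlocal approach to hyperbolic systems goes back to \cite{FRS08}. The operator $\Pi$ was used to study Liv\v{s}ic's equation for Anosov flows in \cite{Gui17}, and Koszul complexes were used for Anosov actions in \cite{GGHW}.
\end{remark*}

Theorem \ref{three} comes from the failure of the corresponding estimate in $C^1$.

\begin{result}[No $C^1$ estimate]\label{C}
Consider an exponentially mixing affine action of $\ZZ^d$ or $\RR^d$, with $d\geq2$ and $\dim X>0$. There is no constant $C_0$ such that every coboundary $\omega$ of a smooth $1$-cochain has a $C^1$ primitive $\eta$ with $\norm{\eta}_{C^1}\leq C_0\norm{\omega}_{C^1}$.
\end{result}

\section{Affine actions and nilmanifolds}

\subsection{Lyapunov exponents}

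We trivialize $TX$ by the vector fields $Vf(x)=\frac{d}{dt}f(\exp(tV)x)|_{t=0}$, where $V\in\g$. The derivative of $\alpha(\la)$ is then a constant matrix $A(\la)$, and
\[
V(U^\la f)=U^\la\bigl((A(\la)V)f\bigr).
\]
There is an invariant splitting $\g=\bigoplus_\chi\g_\chi$, indexed by finitely many linear forms $\chi$ on $\RR^d$ called the \emph{exponents}, such that
\begin{equation}\label{lyap}
\norm{A(\la)|_{\g_\chi}}\leq C(1+|\la|)^Ce^{\chi(\la)}.
\end{equation}

\begin{lemma}\label{surround}
If the action is exponentially mixing and $\dim X>0$, then for every non-zero $a\in\RR^d$ there is an exponent with $\chi(a)>0$.
\end{lemma}

\begin{proof}
Suppose not, and take $\la_k\in\ZZ^d$ at bounded distance from $ka$. Let $f\neq0$ be real, smooth and of mean zero. By \eqref{lyap}, $\norm{U^{\la_k}f}_{C^1}$ grows polynomially. Then \eqref{mixing} with $\varphi=U^{\la_k}f$ gives $\int f^2=0$.
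\end{proof}

\subsection{Function spaces}

We use the Zygmund spaces $C^s_*$, $s\in\RR$ (see \cite[Chapter 13]{Tay}). The space $C^s_*$ equals $C^s$ for non-integer $s>0$ and contains $C^s$ for integers $s\geq0$. A pseudodifferential operator of order $m$ maps $C_*^s$ to $C_*^{s-m}$. Real interpolation between $C^0$ and $C^k$, or between two Zygmund spaces, gives the intermediate Zygmund spaces.

Let $f$ be H\"older with mean zero. By \eqref{mixing}, $U^\la f$ is exponentially small in the dual of $C^\theta$. Hence, with $N=\dim X+1$,
\begin{equation}\label{weak}
\norm{U^\la f}_{C_*^{-N}}+\norm{U^\la f}_{H^{-N}}\leq Ce^{-c|\la|}\norm f_{C^\theta},
\end{equation}
where $H^s$ is the $L^2$-Sobolev space. Since $U^\la f$ is bounded in $L^2$, interpolation gives
\begin{equation}\label{almostL2}
\Pi f\in H^{-\delta}(X)\qquad\text{for every }\delta>0.
\end{equation}

\subsection{Nilmanifolds}\label{nil}

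Now let $G$ be simply connected and nilpotent. We refer to \cite{CG90} for the rational structure that $\Gamma$ defines on $\g$. A point $g\Gamma$ is \emph{rational} if a positive power of $g$ lies in $\Gamma$. Rational points are dense, and their orbits under any group of automorphisms are finite. An automorphism is ergodic exactly when none of its eigenvalues on $\g/[\g,\g]$ is a root of unity \cite{Par69}.

Let a free abelian group $\La$ of finite rank act by automorphisms, and let $W\subset\g$ be a minimal non-zero rational invariant subspace. By Schur's lemma we can identify $W_\QQ$ with a number field $K$, in such a way that $\La$ acts through a homomorphism
\[
\ep:\La\to\OO_K^\times.
\]
If $\ep$ is injective, then the discreteness of the logarithmic embedding of the units gives
\begin{equation}\label{units}
\max_\sigma\log|\sigma\ep(\la)|\geq c|\la|,\qquad \min_\sigma\log|\sigma\ep(\la)|\leq-c|\la|,
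\end{equation}
where $\sigma$ runs over the complex embeddings of $K$.

We rely on two theorems. The first is contained in \cite[Theorem 1.1]{GS15}.

\begin{theorem}[Gorodnik--Spatzier]\label{gs}
An action of $\ZZ^d$ by ergodic automorphisms of a compact nilmanifold is exponentially mixing.
\end{theorem}

A \emph{horizontal character} of a nilmanifold $H/\Delta$ is a continuous homomorphism $H\to\RR/\ZZ$ that vanishes on $\Delta$. These characters form a lattice, on which we fix a norm.

\begin{theorem}[Green--Tao]\label{gt}
Let $Y=H/\Delta$ be a compact nilmanifold and $\theta\in(0,1)$. There are $C,\kappa>0$ with the following property. If $g^q\in\Delta$, and no non-trivial horizontal character of norm less than $R$ vanishes at $g$, then
\[
\Bigl|\frac1q\sum_{t=1}^qF(g^t\Delta)-\int_YF\Bigr|\leq CR^{-\kappa}\norm F_{C^\theta}.
\]
\end{theorem}

\begin{remark*}
For Lipschitz $F$, apply \cite[Theorem 1.16]{GT12} to the sequence $g^t$, with a length that is a multiple of $q$ and tends to infinity. The H\"older version follows by smoothing $F$.
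\end{remark*}

\section{Periodic data}

\subsection{A collection of the notation}

In this section $\La$ is a free abelian group of rank $d\geq0$, acting by ergodic automorphisms. Functions may be complex-valued. We call a H\"older function \emph{null} if it sums to zero over the $\La$-orbit of every rational point, and we write $\Pi_\La$ when the group needs to be specified.

Suppose that $K$ is a number field of degree $n$ and that $\ep:\La\to\OO_K^\times$ is injective. We use the following notation.
\begin{itemize}
\item For $\xi\in K$, $\norm\xi=\max_\sigma|\sigma\xi|$. The field norm of $\xi$ is at most $\norm\xi^n$ in absolute value.
\item A \emph{good prime} is a prime ideal $\pp$ of $\OO_K$ whose norm is a rational prime $p$ unramified in $K$.
\item For a finite set $S$ of good primes with distinct norms, $\qq_S=\prod_{\pp\in S}\pp$ and $q_S=\prod_{\pp\in S}p$. Thus $\OO_K/\qq_S=\ZZ/q_S\ZZ$.
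\item $M_S$ is the image of $\ep(\La)$ in $(\ZZ/q_S\ZZ)^\times$.
\item Given a sequence $S_k$ of such sets, we write $\qq_k$, $q_k$ and $M_k$.
\item The \emph{height} $h_k(b)$ of $b\in M_k$ is the least value of $\max(\norm{\xi_1},\norm{\xi_2})$ over all non-zero pairs $(\xi_1,\xi_2)\in\OO_K^2$ with
\begin{equation}\label{cong}
b\,\xi_1\equiv\xi_2\pmod{\qq_k}.
\end{equation}
\end{itemize}

\subsection{Preparatory lemmas}

\begin{lemma}\label{moduli}
For every $\delta>0$ there are finite sets $S_1\subset S_2\subset\cdots$ of good primes with distinct norms that have the following properties.
\begin{enumerate}
\item[(a)] $\log q_k\geq ck$ for some $c>0$ and all large $k$, while $\log|M_k|=o(k)$.
\item[(b)] For every $S\subset S_k$, the kernel of the reduction $M_k\to M_{S_k\setminus S}$ has at most $q_S^\delta$ elements.
\item[(c)] Fix a non-zero pair $(\xi_1,\xi_2)\in\OO_K^2$. If $k$ is large and $b\in M_k$ satisfies \eqref{cong}, then there is $\la\in\La$ with $\ep(\la)\xi_1=\xi_2$ and $b\equiv\ep(\la)\pmod{\qq_k}$.
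\end{enumerate}
\end{lemma}

The proof is purely number-theoretic and is given in Appendix \ref{appendix}. Properties (a) and (b) show that few elements of $M_k$ have small height.

\begin{lemma}\label{count}
For every $\gamma>0$, the sets in Lemma \ref{moduli} can be chosen so that
\[
\#\{b\in M_k: h_k(b)\leq R\}\leq CR^\gamma\qquad\text{for all $k$ and all $R\geq1$.}
\]
\end{lemma}

\begin{proof}
Let $j$ be the least index with $q_j>(2R^2)^n$. By (a), $j=O(\log 2R)$ and $|M_j|\leq CR^\delta$. This gives the required bound when $k\leq j$, provided that $\delta\leq\gamma$.

Let $k>j$. Suppose that $b,b'\in M_k$ have height at most $R$, attained by $(\xi_1,\xi_2)$ and $(\xi_1',\xi_2')$, and that they have the same image in $M_j$. We have $\xi_1\neq0$, since otherwise $\xi_2$ would be a non-zero element of $\qq_k$ with norm less than $q_k$. Likewise $\xi_1'\neq0$. The element $\xi_1\xi_2'-\xi_2\xi_1'$ lies in $\qq_j$ and has norm less than $q_j$, so it is zero. Therefore
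\[
(b-b')\,\xi_1\xi_1'\equiv0\pmod{\qq_k}.
\]
Let $S$ be the set of primes in $S_k$ that divide $\xi_1\xi_1'$. Then $q_S\leq R^{2n}$, and $b'/b$ lies in the kernel of $M_k\to M_{S_k\setminus S}$. By (b), the order of $b'/b$ is at most $R^{2n\delta}$.

An abelian group with $d$ generators has at most $m^d$ elements of order $m$, and hence at most $L^{d+1}$ elements of order at most $L$. So each fiber of $M_k\to M_j$ contains at most $R^{2n(d+1)\delta}$ elements of height at most $R$. It remains to take $\delta=\gamma/(2n(d+1)+1)$.
\end{proof}

A connected rational invariant subgroup of the center of $G$ defines a torus $T$ that acts freely on $X$, with a nilmanifold as quotient. We call $T$ an \emph{invariant central torus}. For a character $\eta$ of $T$, put
\[
f_\eta(x)=\int_Tf(zx)\,\overline{\eta(z)}\,dz,
\]
and write $f_T$ for the component corresponding to the trivial character. The same notation applies to distributions.

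\begin{lemma}\label{reductions}
Let $f$ be null.
\begin{enumerate}
\item[(a)] We have $\int f=0$.
\item[(b)] Let $\La'\subset\La$ have finite index, and let $f'=\sum_\mu U^\mu f$, where $\mu$ runs over coset representatives. Then $f'$ is null for $\La'$, and $\Pi_{\La'}f'=\Pi_\La f$.
\item[(c)] If $T$ is an invariant central torus, then $f_T$ is null on $X/T$. If $\La$ acts trivially on $T$, then every $f_\eta$ is null on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Gamma_k$ be the group generated by the $k!$-th roots of the elements of $\Gamma$. Then $\Gamma_k/\Gamma$ is a finite invariant set of rational points. Any limit of the uniform measures on these sets is invariant under the dense subgroup $\bigcup_k\Gamma_k$, so it is Haar measure.

(b) The average of $f'$ over $\La'x$ is $[\La:\La']$ times the average of $f$ over $\La x$. The second assertion is a rearrangement of the series.

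(c) A rational point of $X/T$ lifts to a rational point $x$. Let $T[m]$ be the $m$-torsion subgroup of $T$. The finite invariant set $\La(T[m]x)$ consists of rational points. Its fibers over the orbit in $X/T$ have equal size and are unions of $T[m]$-orbits. Letting $m\to\infty$ proves the first assertion. If $\La$ acts trivially on $T$, then $f(z\,\cdot)$ is null for every torsion point $z$, and $f_\eta$ is a uniform limit of linear combinations of these functions.
\end{proof}

\subsection{Irreducible case}

\begin{theorem}\label{irred}
Let $Y=H/\Delta$ be a compact nilmanifold whose Lie algebra is $W\oplus[W,W]$, where $W$ is rational and $[W,W]$ is central (possibly zero). Let $\La$ act by automorphisms that preserve $W$. Suppose that $W_\QQ$ is identified with a number field $K$, and that $\La$ acts on it through an injective homomorphism $\ep:\La\to\OO_K^\times$. Then $\Pi f=0$ for every null function $f$ on $Y$.
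\end{theorem}

\begin{proof}
The action is by ergodic automorphisms, and $\int f=0$. Let $f\in C^\theta$ and let $\varphi$ be smooth. Let $\kappa$ be the exponent that Theorem \ref{gt} provides for $Y\times Y$ and $\theta$, and choose the sets $S_k$ as in Lemma \ref{count} with $\gamma=\kappa/2$. The set $\log\Delta$ contains a rational lattice of the Lie algebra. After rescaling the identification $W_\QQ=K$, we may therefore assume that
\begin{equation}\label{scale}
\exp\bigl(v+\tfrac12[v',v'']\bigr)\in\Delta\qquad\text{for all }v,v',v''\in\OO_K.
\end{equation}

\emph{A finite invariant set.} Write $q=q_k$ and $\qq=\qq_k$. The ideals $\qq$ and $q\qq^{-1}$ are coprime, so there is $e\in\OO_K$ with
\[
e\equiv1\pmod{\qq^2},\qquad e\equiv0\pmod{(q\qq^{-1})^2}.
\]
Put $g=\exp(e/q)$. Since $g^q\in\Delta$, the rational point $y_t=g^t\Delta$ depends only on $t\in\ZZ/q\ZZ$.

Given $\la\in\La$, choose an integer $b\equiv\ep(\la)\pmod{\qq^2}$. This is possible because $\OO_K/\qq^2=\ZZ/q^2\ZZ$. Then $(\ep(\la)-b)e=q^2v$ with $v\in\OO_K$, and
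\[
\alpha(\la)(g^t)=\exp\Bigl(\frac{tb}{q}e+tqv\Bigr)=g^{bt}\exp\Bigl(tqv-\frac{t^2b}2[e,v]\Bigr).
\]
By \eqref{scale}, $\alpha(\la)y_t=y_{bt}$. So $\La$ acts on these points through $M_k$. Define
\[
c_k(b)=\frac1q\sum_{t\bmod q}f(y_{bt})\,\varphi(y_t),\qquad b\in M_k.
\]
For each $t$, the sum $\sum_{b\in M_k}f(y_{bt})$ is a multiple of the sum of $f$ over the orbit of $y_t$. Hence
\begin{equation}\label{zero}
\sum_{b\in M_k}c_k(b)=0.
\end{equation}

\emph{Equidistribution.} A horizontal character of $Y$ is determined by its restriction to $W$. This restriction is $w\mapsto\Tr(\xi w)$ for some $\xi$ in the inverse different. If $D_K$ is the discriminant, then $\xi'=D_K\xi\in\OO_K$. For $\pp\in S_k$, the ring $\OO_K/p\OO_K$ is a product of fields, and $e$ is the idempotent of the factor $\OO_K/\pp=\ZZ/p\ZZ$. It follows that $\Tr(\xi'e)\equiv\xi'\pmod\pp$. So if the character vanishes at $g$, then $\xi'\in\qq$. A non-zero element of $\qq$ has $\norm{\xi'}\geq q^{1/n}$, and Theorem \ref{gt} shows that the points $y_t$ equidistribute in $Y$ as $k\to\infty$. In particular, for fixed $\la$,
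\begin{equation}\label{head}
c_k(\ep(\la))\longrightarrow\int_YU^\la f\cdot\varphi.
\end{equation}

In the same way, if the horizontal character of $Y\times Y$ given by $(\xi_1,-\xi_2)$ vanishes at $(g^b,g)$, then $(D_K\xi_1,D_K\xi_2)$ satisfies \eqref{cong}. If this character is non-trivial, its norm is therefore at least a constant times $h_k(b)$. Theorem \ref{gt} applied to $f\otimes\varphi$ gives
\begin{equation}\label{tail}
|c_k(b)|\leq C\,h_k(b)^{-\kappa},
\end{equation}
with $C$ independent of $k$ and $b$.

\emph{Passage to the limit.} Fix $R\geq1$. By \eqref{tail}, Lemma \ref{count} and a dyadic decomposition, the terms of \eqref{zero} with $h_k(b)>R$ contribute $O(R^{-\kappa/2})$, uniformly in $k$.

Let $\La(R)$ be the finite set of $\la$ for which $\ep(\la)=\xi_2/\xi_1$ with $\xi_i\in\OO_K$ and $\norm{\xi_i}\leq R$. By Lemma \ref{moduli}(c), for large $k$ the map $\la\mapsto\ep(\la)\bmod\qq_k$ is a bijection from $\La(R)$ to $\{b\in M_k:h_k(b)\leq R\}$. Letting $k\to\infty$ in \eqref{zero} and using \eqref{head}, we find
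\[
\sum_{\la\in\La(R)}\int_YU^\la f\cdot\varphi=O(R^{-\kappa/2}).
\]
The sets $\La(R)$ exhaust $\La$, and the full series converges absolutely by Theorem \ref{gs}. So its sum is zero.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

\begin{proof}
We use induction on $d+\dim X$. If $d=0$ or $X$ is a point, then a null function is zero. Assume that both numbers are positive, and let $f$ be null. By Lemma \ref{reductions}(b) we may replace $\La$ by a subgroup of finite index. By Lemma \ref{reductions}(c) and the inductive hypothesis,
\begin{equation}\label{quot}
(\Pi f)_T=\Pi(f_T)=0\qquad\text{for every non-trivial invariant central torus }T.
\end{equation}
Let $\z$ be the center of $\g$.

\smallskip
\emph{Case 1: some eigenvalue of the action on $\z$ is not a root of unity.}
There is then a minimal rational invariant subspace $W\subset\z$ for which $\ep(\La)$ is infinite. After passing to finite index we may assume that $\ep(\La)$ is torsion-free, so that $\La=\La_0\oplus\La_1$ with $\La_0=\ker\ep$ and $\La_1\neq0$. Let $T$ be the torus defined by $W$. In view of \eqref{quot}, we must show that $(\Pi f)_\eta=0$ for each non-trivial character $\eta$ of $T$.

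We have $(U^\la f)_\eta=U^\la(f_{\eta\circ\alpha(-\la)})$. For $\la\in\La_1$, the norm of the character $\eta\circ\alpha(-\la)$ grows exponentially in $|\la|$, by \eqref{units}. Since $f$ is H\"older, the sup norm of $(U^\la f)_\eta$ decays exponentially. Its H\"older norm grows at most exponentially. By interpolation,
\[
F=\sum_{\la\in\La_1}(U^\la f)_\eta
\]
converges in $C^{\theta'}$ for some $\theta'>0$.

We claim that $F$ is null for $\La_0$. Let $x$ be rational, and let $\La_i'\subset\La_i$ be subgroups of finite index that fix $x$. Form $f'$ as in Lemma \ref{reductions}(b) for the subgroup $\La_0'\oplus\La_1'$. On the torus $Tx$, the group $\La_0'$ acts trivially and $\La_1'$ acts by automorphisms. So the restriction of $f'$ to $Tx$ is null for $\La_1'$. Apply Theorem \ref{irred} to it, and test against $\overline\eta$. Since $\La_0$ commutes with $T$, we obtain
\[
0=\sum_{\la\in\La_1'}(U^\la f')_\eta(x)=\sum_{\mu\in\La_0/\La_0'}F(\alpha(\mu)x),
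\]
which proves the claim. The rank of $\La_0$ is less than $d$, so $(\Pi f)_\eta=\Pi_{\La_0}F=0$ by induction.

\smallskip
In the remaining cases we may assume that $\La$ acts unipotently on $\z$. Let $\z_0\neq0$ be the subspace of fixed vectors in $\z$, and let $T_0$ be its torus.

\smallskip
\emph{Case 2: $\dim\z_0\geq2$.}
For each character $\eta$ of $T_0$, the function $f_\eta$ is null by Lemma \ref{reductions}(c). It is invariant under the identity component of $\ker\eta$, which is a non-trivial invariant central torus. So \eqref{quot} applied to $f_\eta$ gives $(\Pi f)_\eta=\Pi(f_\eta)=0$.

\smallskip
\emph{Case 3: $\dim\z_0=1$.}
Ergodicity rules out $\g=\z$. So $\z_2=\{V:[V,\g]\subset\z\}$ is strictly larger than $\z$. The bracket embeds $\z_2/\z$ equivariantly in $\mathrm{Hom}(\g/[\g,\g],\z)$. Hence for $\la\neq0$, no eigenvalue of $A(\la)$ on $\z_2/\z$ is a root of unity. Consequently there is a minimal rational invariant subspace $W\subset\z_2$, with $W\cap\z=0$, for which $\ep$ is injective. The action on $[W,W]\subset\z$ is both semisimple and unipotent, so $[W,W]\subset\z_0$. Put $H=\exp(W\oplus[W,W])$.

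For each non-zero exponent $\chi$ of $W$, the space $W\cap\g_\chi$ contains one of the archimedean completions of $K$ that make up $W=K\otimes\RR$. No form $w\mapsto\Tr(\xi w)$ with $\xi\in K^\times$ vanishes on such a completion. We can therefore choose $u_\chi\in W\cap\g_\chi$ lying in no proper rational subspace of $W$. The bracket $[u_\chi,u_{\chi'}]$ belongs to the line $\z_0$ and is zero unless $\chi'=-\chi$. By rescaling one vector in each opposite pair, we arrange that $\exp[u_\chi,u_{\chi'}]\in\Gamma$ for all $\chi,\chi'$. The translations
\[
L_\chi\varphi(x)=\varphi(\exp(u_\chi)x)
\]
then commute. Let $Q=\prod_\chi(L_\chi-1)$.

We first show that $Q\,\Pi f=0$. For each $\la\neq 0$, \eqref{units} gives $\chi$ with $\chi(\la)\leq-c|\la|$. For this $\chi$, the sup norm of $(L_\chi-1)U^\la f$ is exponentially small, because $f$ is H\"older. Since the factors of $Q$ commute, the series $Q\,\Pi f=\sum_\la QU^\la f$ converges uniformly to a continuous function. Let $x$ be rational, let $\La'$ be its stabilizer, and form $f'$ as in Lemma \ref{reductions}(b). The orbit $Y=Hx$ is a compact nilmanifold on which $\La'$ acts by automorphisms, and its rational points are rational in $X$. Theorem \ref{irred} gives $\Pi_{\La'}(f'|_Y)=0$. The translations $L_\chi$ preserve $Y$, so the function $Q\,\Pi f=\sum_{\la\in\La'}QU^\la f'$ vanishes on $Y$. Rational points are dense, and so $Q\,\Pi f=0$.

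Now let $\eta$ be a character of the torus defined by the whole center $\z$. If $\eta$ is trivial on $T_0$, then $(\Pi f)_\eta=0$ by \eqref{quot}. Assume that it is not. We know that $Q(\Pi f)_\eta=0$. By \eqref{almostL2}, it suffices to show that each $L_\chi-1$ is injective on the space of distributions $\mathcal D\in H^{-1/4}$ with $\mathcal D=\mathcal D_\eta$.

Write $\eta(\exp Z)=e^{2\pi i\vartheta(Z)}$, where $\vartheta$ is a rational linear form on $\z$. The non-zero invariant subspace $[W,\g]\subset\z$ contains a non-zero fixed vector, so it contains $\z_0$. Hence $\{w\in W:\vartheta([w,\g])=0\}$ is a proper rational subspace of $W$. So there is $V\in\g$ with $\vartheta([u_\chi,V])=1$. Write $L=L_\chi$. For smooth $\varphi=\varphi_\eta$ we have
\[
VL^k\varphi=L^kV\varphi+2\pi ik\,L^k\varphi.
\]
Integrating by parts twice gives $\langle L^k\varphi,\varphi\rangle=O(k^{-2})$. The averages $\varphi_m=\frac1m\sum_{k=1}^mL^k\varphi$ therefore satisfy
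\[
\norm{\varphi_m}_{L^2}=O(m^{-1/2}),\qquad\norm{\varphi_m}_{H^1}=O(m),\qquad\text{and hence}\qquad\norm{\varphi_m}_{H^{1/4}}=O(m^{-1/8}).
\]
If $L\mathcal D=\mathcal D$, then $\langle\mathcal D,\varphi\rangle=\langle\mathcal D,\varphi_m\rangle\to0$. So $\mathcal D=0$, and the induction is complete.
\end{proof}

\section{The coboundary equation}

In this section $\alpha$ is an exponentially mixing affine action of $\ZZ^d$. We identify $T^*X$ with $X\times\g^*$, and write $\xi_\chi$ for the restriction of $\xi\in\g^*$ to $\g_\chi$. Put
\[
\Sigma_\la=\{\xi\neq0:\ \xi_\chi=0\text{ whenever }\chi(\la)\leq0\}.
\]
There are finitely many of these cones, and each is invariant under all the transposes $A(\mu)^*$. The \emph{microsupport} of a pseudodifferential operator is the complement of the largest open conic set on which its full symbol decays rapidly. The microsupport of a product lies in that of each factor, and conjugation by a diffeomorphism moves the microsupport by the induced map on $T^*X$.

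\subsection{A preparatory lemma}

The next lemma says that $U^\la f$ concentrates on $\Sigma_\la$.

\begin{lemma}\label{decay}
Let $\Sigma$ be one of the cones above, and let $T$ be a pseudodifferential operator of order zero whose microsupport is disjoint from $X\times\Sigma$. For $0<t<s$ there are $C,c>0$ such that
\[
\norm{TU^\la f}_{C^t}\leq Ce^{-c|\la|}\norm f_{C^s}
\]
for all $f$ of mean zero and all $\la$ with $\Sigma_\la=\Sigma$.
\end{lemma}

\begin{proof}
Let $(V_i)$ be a basis of $\bigoplus_{\chi(\la)\leq0}\g_\chi$, which is the annihilator of $\Sigma$. The operator $P=\sum_iV_i^2$ is elliptic outside $X\times\Sigma$. Take an integer $m>s/2$. A microlocal parametrix gives $T=T'P^m+T''$, with $T'$ of order $-2m$ and $T''$ smoothing. By \eqref{lyap}, $\norm{P^mU^\la h}_{C^0}\leq C(1+|\la|)^C\norm h_{C^{2m}}$. Therefore
\[
\norm{TU^\la h}_{C_*^{2m}}\leq C(1+|\la|)^C\norm h_{C^{2m}},\qquad\norm{TU^\la h}_{C_*^0}\leq C\norm h_{C^0}.
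\]
Interpolation gives $\norm{TU^\la f}_{C^s_*}\leq C(1+|\la|)^C\norm f_{C^s}$. By \eqref{weak}, $TU^\la f$ is exponentially small in $C_*^{-N}$. It is therefore exponentially small in $C^{t'}_*$ for each $t'<s$. Taking $t<t'<s$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

\begin{proof}
We deform an equivariant operator-valued $d$-form on the lattice $\ZZ^d$ into a scalar form of total mass one. The deformation is arranged so that Lemma \ref{decay} applies to the transgression.

\emph{Symbols.} Regard the exponents as vectors in $\RR^d$, and fix Euclidean norms on the spaces $\g_\chi^*$. For a large integer $M$ and $\xi\neq0$, put
\[
\Psi_0(\xi)=\frac{\sum_\chi|\xi_\chi|^2\chi}{\sum_\chi|\xi_\chi|^2},\qquad
\Psi(\xi)=\frac1{M^d}\sum_{\mu\in\{1,\dots,M\}^d}\Psi_0(A(\mu)^*\xi).
\]
Then $\Psi(A(e_j)^*\xi)=\Psi(\xi)+O(1/M)$. Let $v(\la)$ be a point of $\frac1M\ZZ^d$ nearest to $\la/\max(|\la|_\infty,M)$. The function $v$ takes finitely many values, and $v(\la+e_j)=v(\la)+O(1/M)$. For $(\la,k)\in\ZZ^d\times\{0,\dots,M\}$, define
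\[
\Phi(\la,k,\xi)=\Bigl(1-\frac kM\Bigr)\Psi(\xi)+\frac kM\,v(\la)\in\RR^d.
\]
If $\xi\in\Sigma_\la$, then $\Psi(\xi)$ lies in the convex hull of $\{\chi:\chi(\la)>0\}$. Every point of this hull has positive inner product with $\la$. There are finitely many such hulls, so their distance from the origin is bounded below. Hence there is $c_0>0$, independent of the large integer $M$, such that
\begin{equation}\label{nonzero}
|\Phi(\la,k,\xi)|_\infty\geq c_0\qquad\text{whenever }|\la|_\infty\geq M\text{ and }\xi\in\Sigma_\la.
\end{equation}

For each smooth function $p$ on $\g^*\setminus\{0\}$ that is homogeneous of degree zero, fix a quantization $\Op(p)$. Using local charts, we can do this so that if $p$ equals a constant $a$ on an open cone, then the microsupport of $\Op(p)-aI$ misses that cone. For constant symbols we take $\Op(a)=aI$. Let $\rho$ be a smooth function equal to $0$ on $(-\infty,-1/M]$ and to $1$ on $[1/M,\infty)$. Define
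\[
P_i(\la,k)=U^{-\la}\,\Op\bigl(\rho(\Phi_i(\la,k,\cdot))\bigr)\,U^\la,\qquad i=1,\dots,d.
\]

\emph{A closed form.} We use operator-valued cubical forms on $\ZZ^d\times\{0,\dots,M\}$, with $k$ as the coordinate of index $0$. They are generated by operator-valued functions $F$ and anticommuting symbols $dx_0,\dots,dx_d$, subject to
\[
dx_j\,F=F(\cdot+e_j)\,dx_j,\qquad dF=\sum_j(\nabla_jF)\,dx_j,\qquad\nabla_jF=F(\cdot+e_j)-F.
\]
The differential is the graded commutator with $\sum_j dx_j$. It satisfies the Leibniz rule and has square zero. So the form
\[
\Omega=dP_1\,dP_2\cdots dP_d=\sum_{j=0}^d\Omega_j\,dx_0\cdots\widehat{dx_j}\cdots dx_d
\]
is closed, which means that $\sum_j(-1)^j\nabla_j\Omega_j=0$. Summing this identity over $0\leq k<M$ gives
\begin{equation}\label{transgress}
\Omega_0(\la,0)-\Omega_0(\la,M)=\sum_{j=1}^d\nabla_j\tau_j(\la),\qquad\text{where }\ \tau_j(\la)=(-1)^j\sum_{k=0}^{M-1}\Omega_j(\la,k).
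\end{equation}

At $k=0$ the symbols do not depend on $\la$. So $\Omega_0(\la,0)=U^{-\la}BU^\la$ for a fixed pseudodifferential operator $B$ of order zero.

At $k=M$ the $P_i$ are the scalars $p_i=\rho(v_i(\la))$, and $\Omega_0(\la,M)$ is a scalar $w(\la)$. It vanishes when $|\la|_\infty\geq M$, because some $p_i$ is then constant on the unit cube at $\la$. We claim that $\sum_\la w(\la)=1$. On the faces $\la_i=L$ and $\la_i=-L$ of a large box $[-L,L]^d$, the function $p_i$ equals $1$ and $0$ respectively. Stokes' formula for $p_1\,dp_2\cdots dp_d$ therefore reduces the sum to that of $dp_2\cdots dp_d$ over the face $\la_1=L$. Repeating this $d$ times proves the claim.

\emph{The transgression.} Put $T_j(\la)=U^\la\tau_j(\la)U^{-\la}$. This is a pseudodifferential operator of order zero. It depends only on $j$ and on the values of $v$ on the unit cube at $\la$, so it ranges over a finite set.

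Suppose that $|\la|_\infty\geq M$ and $\xi\in\Sigma_\la$, and fix $k<M$. By \eqref{nonzero} there is $i$ with $|\Phi_i(\la,k,\xi)|\geq c_0$. For each vertex $(\la',k')$ of the unit cube at $(\la,k)$,
\[
\Phi_i\bigl(\la',k',A(\la'-\la)^*\xi\bigr)=\Phi_i(\la,k,\xi)+O(1/M).
\]
We fix $M$ so large that all these numbers have the same sign and exceed $1/M$ in absolute value. Then the operators $U^\la P_i(\la',k')U^{-\la}$ are all microlocally equal to $I$ near $X\times\{\xi\}$, or all microlocally equal to $0$ there. Every term of $U^\la\Omega_j(\la,k)U^{-\la}$ has a difference of two of them as a factor. It follows that the microsupport of $T_j(\la)$ is disjoint from $X\times\Sigma_\la$ whenever $|\la|_\infty\geq M$. By Lemma \ref{decay}, the series
\[
\widetilde R_jf=\sum_{\la\in\ZZ^d}T_j(\la)U^\la f
\]
converges in $C^t$, and $\norm{\widetilde R_jf}_{C^t}\leq C_{s,t}\norm f_{C^s}$.

Now multiply \eqref{transgress} on the left by $U^\la$. This gives
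\[
BU^\la-w(\la)U^\la=\sum_{j=1}^d\Bigl(U_j^{-1}T_j(\la+e_j)U^{\la+e_j}-T_j(\la)U^\la\Bigr).
\]
Applying this to $f$ and summing over $\la$, we obtain
\[
\sum_\la w(\la)U^\la f=B\,\Pi f+\sum_{j=1}^d(U_j-1)U_j^{-1}\widetilde R_jf.
\]
Since $w$ has finite support and total mass one, $1-\sum_\la w(\la)U^\la=\sum_j(U_j-1)Q_j$ for some Laurent polynomials $Q_j$ in $U_1,\dots,U_d$. The theorem holds with $R_j=Q_j+U_j^{-1}\widetilde R_j$.
\end{proof}

\subsection{Intermediate cohomology}

The higher-rank trick of \cite{KS94} now handles the lower degrees. We will need the estimate in degree one in the next section. For $0<s\leq\infty$, write $C^{s-}=\bigcap_{t<s}C^t(X)$.

\begin{proposition}\label{intermediate}
For $1\leq n\leq d-1$, every $n$-cocycle with values in $C^{s-}$ is cohomologous to a constant by a cochain with values in $C^{s-}$. If $d\geq2$ and $(b_j)$ is a $1$-cocycle of class $C^{1/2}$, then there is a continuous function $u$ with
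\[
b_j-\int b_j=(U_j-1)u\quad\text{for all }j,\qquad\norm u_{C^0}\leq C\norm{b_1}_{C^{1/2}}.
\]
\end{proposition}

\begin{proof}
Let $E$ be the space of functions of mean zero in $C^{s-}$, and let $\Pi_k$ be the operator $\Pi$ for the subgroup generated by $e_1,\dots,e_k$. Suppose that $f\in E$ and $(U_{k+1}-1)f\in\sum_{j\leq k}(U_j-1)E$, where $0\leq k<d$. Then $\Pi_kf$ is invariant under $U_{k+1}$. By \eqref{mixing}, $U_{k+1}^l\Pi_kf\to0$ weakly as $l\to\infty$. So $\Pi_kf=0$, and Theorem \ref{B} gives $f\in\sum_{j\leq k}(U_j-1)E$. Thus $U_1-1,\dots,U_d-1$ is a regular sequence on $E$, and its Koszul complex is exact in degrees less than $d$.

For the last assertion we may assume that the $b_j$ have mean zero. Since $(U_2-1)b_1=(U_1-1)b_2$, the same argument gives $\Pi_1b_1=0$. Theorem \ref{B} in rank one gives $b_1=(U_1-1)u$ with the stated bound. Each function $b_j-(U_j-1)u$ is $U_1$-invariant and has mean zero, so it vanishes.
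\end{proof}

\section{The $C^1$ case}

We construct smooth $1$-cochains that are almost closed in the $C^1$ norm but are far from every closed cochain. They are built in a thin tube around a curve, using a logarithmic cutoff. The mechanism is the one behind the failure of Korn's inequality at the endpoint exponents, and of the Lipschitz solvability of the divergence equation \cite{Orn62,McM98}.

\subsection{The construction}

Let $\Ac$ be $\ZZ^d$ or $\RR^d$, with counting or Lebesgue measure. In the second case we identify $\Ac$ with $\aaa\subset\g_0$, and in the first case we put $\aaa=0$. Let $\chi_1,\dots,\chi_m$ be the non-zero exponents. Choose non-zero vectors $V_i\in\g_{\chi_i}$, and covectors $\ell_i$ that vanish on all the other Lyapunov spaces and satisfy $\ell_i(V_i)=1$. Fix $x_0\in X$ and put
\[
V=V_1+\dots+V_m,\qquad\gamma(t)=\exp(tV)x_0,\qquad\tilde\ell_i=\ell_i-\ell_1.
\]
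Each $\tilde\ell_i$ vanishes on $\aaa\oplus\RR V$.

Let $\mathfrak c$ be a complement of $\aaa\oplus\RR V$ in $\g$. For a small $t_0>0$, the map
\[
(a,t,z)\mapsto\exp(a)\exp(z)\gamma(t)
\]
is a chart, defined for $|t|<2t_0$ and for small $a\in\aaa$ and $z\in\mathfrak c$. Fix a bump function $\beta\geq0$ of integral one on $\aaa$, supported near the origin, with $\beta=1$ if $\aaa=0$. Fix a bump function $\zeta$ on $(-2t_0,2t_0)$ that equals $1$ on $[0,t_0]$. For small $r>0$, choose a smooth function $\kappa_r:\mathfrak c\to[0,1]$ that equals $1$ near $0$, is supported in $|z|\leq r$, and satisfies $|z|\,|\nabla\kappa_r(z)|\leq r$. A slowly varying function of $\log|z|$ will do. In the chart, define
\[
\varphi_i=\beta(a)\,\zeta(t)\,\kappa_r(z)\,\tilde\ell_i(z),
\]
and extend $\varphi_i$ by zero. In our trivialization of $T^*X$,
\begin{equation}\label{dphi}
\varphi_i=O(r),\qquad d\varphi_i=\beta(a)\,\zeta(t)\,\kappa_r(z)\;\tilde\ell_i\circ A(-a)+O(r),
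\end{equation}
and the error terms vanish at $z=0$.

Next let $L$ be large, and let $\rho$ be a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. On $\RR^d$, define a function $\psi$ and $1$-forms $c_i$ by
\[
\psi=\prod_i\rho(\chi_i-L),\qquad c_i=\Bigl(\prod_{j\neq i}\rho(\chi_j-L)\Bigr)\,d\bigl(\rho(\chi_i-L)\bigr).
\]
By Lemma \ref{surround}, these are supported in a ball of radius $O(L)$. The form $c_i$ is supported where $\chi_i\geq L$, and $\sum_ic_i=d\psi$. Define a $1$-form on $\RR^d$ with values in $C^\infty(X)$ by
\[
\Theta(y)=\int_{\Ac}\sum_ic_i(y+\mu)\,U^{-\mu}\varphi_i\,d\mu.
\]
It satisfies $\Theta(y+\la)=U^\la\Theta(y)$ for $\la\in\Ac$. It determines a smooth $1$-cochain $\eta^0$: we take $\eta^0=\Theta(0)$ if $\Ac=\RR^d$, and $\eta^0_j=\int_0^{e_j}\Theta$ if $\Ac=\ZZ^d$. The coboundary $\di\eta^0$ is obtained from $d\Theta$ in the same way, by evaluating at $0$ or by integrating over unit squares.

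\begin{lemma}\label{almostclosed}
There is a constant $C$, independent of $L$, such that
\[
\limsup_{r\to0}\norm{\di\eta^0}_{C^1}\leq CL^Ce^{-L}.
\]
For fixed $L$, and uniformly for $y\in[0,1]^d$, the form $\Theta(y)$ is bounded in $C^1(X)$ and tends to zero in $C^{1/2}(X)$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $y\in[0,1]^d$. Each coefficient of $d\Theta(y)$ is an integral, over $|\mu|\leq CL$, of functions $U^{-\mu}\sum_is_i\varphi_i$. Here $s_i$ is a coefficient of $dc_i(y+\mu)$. The $s_i$ are bounded, they sum to zero, and $s_i=0$ unless $\chi_i(\mu)\geq L-C$. In particular $\sum_is_i\tilde\ell_i=\sum_is_i\ell_i$. By \eqref{dphi} and \eqref{lyap}, the $C^1$ norm of such a function is at most
\[
C\sum_i|s_i|\,\norm{A(-\mu)|_{\g_{\chi_i}}}+O_L(r)\leq CL^Ce^{-L}+O_L(r).
\]
This proves the first assertion. The second follows from \eqref{dphi} by interpolation.
\end{proof}

For each $i$, choose $\la_i\in\ZZ^d$ with $\chi_i(\la_i)<0$, and a path of lattice edges from $0$ to $\la_i$. Let $p_i$ be the infinite path obtained by repeating it periodically. These choices do not depend on $L$ or $r$. The vector $A(\mu)V_i$ decays exponentially as $\mu$ moves along $p_i$. By equivariance and Lemma \ref{almostclosed}, so does $\norm{V_i\Theta(y)}_{C^0}$, uniformly in $r$. Hence
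\[
J=\sum_{i=1}^m\int_{p_i}V_i\Theta
\]
is a continuous function on $X$.

\begin{lemma}\label{flux}
If $L$ is large, then $\int_0^{t_0}J(\gamma(t))\,dt\to t_0$ as $r\to0$.
\end{lemma}

\begin{proof}
Let $\nu\in\Ac$ be non-zero. Then $A(\nu)V\notin\aaa\oplus\RR V$, since otherwise all the numbers $\chi_i(\nu)$ would be equal, contrary to Lemma \ref{surround}. The solutions $(\nu,t,t')$ of $\alpha(\nu)\gamma(t)=\gamma(t')$ with $\nu\neq0$ are therefore isolated, and so they are countable. Fix $t\in[0,t_0]$ that occurs in no such solution.

Consider the quantity
\[
V_i(U^{-\mu}\varphi_j)(\gamma(t))=d\varphi_j\big|_{\alpha(-\mu)\gamma(t)}\bigl(A(-\mu)V_i\bigr).
\]
It vanishes for small $r$ unless $\alpha(-\mu)\gamma(t)$ is a point of the chart with $z=0$. By the choice of $t$, the coordinates of that point can only be $(-\mu,t,0)$. In that case \eqref{dphi} shows that the quantity equals $\beta(-\mu)\,\tilde\ell_j(V_i)$. (If $\Ac=\ZZ^d$, we read $\beta(-\mu)$ as the indicator function of $\mu=0$.)

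We have $\tilde\ell_j(V_i)=\delta_{ij}-\delta_{i1}$, and so $\sum_j\tilde\ell_j(V_i)\,c_j=c_i-\delta_{i1}\,d\psi$. By dominated convergence,
\[
\lim_{r\to0}\int_0^{t_0}J(\gamma(t))\,dt=t_0\int_\Ac\beta(-\mu)\Bigl(\sum_i\int_{p_i+\mu}c_i-\int_{p_1+\mu}d\psi\Bigr)d\mu.
\]
The exponent $\chi_i$ is bounded above on $p_i$, so $c_i$ vanishes on $p_i+\mu$ when $L$ is large. Along $p_1+\mu$, the function $\psi$ goes from $1$ to $0$. The expression in parentheses is therefore $1$.
\end{proof}

\subsection{Proof of Theorem \ref{C}}

\begin{proof}
Suppose that $C_0$ exists. Choose a $C^1$ cochain $\eta$ with $\di\eta=\di\eta^0$ and $\norm\eta_{C^1}\leq C_0\norm{\di\eta^0}_{C^1}$. In what follows, constants are independent of $L$ and $r$, and $o(1)$ refers to $r\to0$ with $L$ fixed.

Put $\bar\eta_j=\eta_j$ if $\Ac=\ZZ^d$, and $\bar\eta_j=\int_0^1U^{se_j}\eta_j\,ds$ if $\Ac=\RR^d$. Since $\eta^0-\eta$ is closed, the functions
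\[
b_j=\int_0^{e_j}\Theta-\bar\eta_j
\]
form a $C^1$ cocycle for the action of $\ZZ^d$. Proposition \ref{intermediate} and Lemma \ref{almostclosed} give a continuous function $u$ such that each $b_j-(U_j-1)u$ is constant and
\[
\norm u_{C^0}\leq C\norm\eta_{C^1}+o(1).
\]

Sum the cocycle along $p_i$ from $0$ to $k\la_i$. The result is $U^{k\la_i}u-u$, up to a constant. Apply $V_i$ and let $k\to\infty$. By mixing, $V_iU^{k\la_i}u\to0$ as a distribution. The differentiated sum converges uniformly, because $A(\mu)V_i$ decays exponentially along $p_i$. Adding over $i$, we find that the distribution $Vu$ is a continuous function, and that
\[
\norm{Vu+J}_{C^0}\leq C\norm\eta_{C^1}.
\]
Since $u$ and $Vu$ are continuous, $\int_0^{t_0}Vu(\gamma(t))\,dt=u(\gamma(t_0))-u(\gamma(0))$. Lemmas \ref{flux} and \ref{almostclosed} now give
\[
t_0\leq2\norm u_{C^0}+C\norm\eta_{C^1}+o(1)\leq CC_0L^Ce^{-L}+o(1).
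\]
Letting $r\to0$ and then $L\to\infty$ gives a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{one}, \ref{two} and \ref{three}}

\begin{proof}[Proof of Theorem \ref{one}]
The action is exponentially mixing by Theorem \ref{gs}. Theorem \ref{A} shows that (1) implies (2). On real H\"older functions of mean zero, the form $\langle\Pi f,\varphi\rangle$ is symmetric and positive semi-definite, because it is the limit of the normalized covariances of sums over large boxes. By the Cauchy--Schwarz inequality, (2) implies that $\Pi f=0$. Theorem \ref{B} then gives (3) and the estimate, with $g_j$ the real part of $R_jf$. It is clear that (3) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
By the Franks--Manning theorem \cite{Man74}, the Anosov element is topologically conjugate to a hyperbolic automorphism. The conjugacy and its inverse are H\"older \cite[Theorem 19.1.2]{KH95}. A homeomorphism that commutes with a hyperbolic automorphism of a nilmanifold is affine \cite{Wal70}. We may therefore assume that the whole action is affine.

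The action permutes the finitely many fixed points of the hyperbolic automorphism. So a subgroup $\La'$ of finite index $m$ fixes the identity coset, and acts by automorphisms. Its non-zero elements are transitive, and hence ergodic. The function $f'=\sum_{\mu\in\ZZ^d/\La'}U^\mu f$ sums to zero over every finite $\La'$-orbit. By Theorem \ref{one}, it is a finite sum of terms $(U^\la-1)g$ with $g$ H\"older. The same is true of $f'-mf$, and therefore of $f$. Finally, each $U^\la-1$ lies in the ideal generated by $U_1-1,\dots,U_d-1$ in the ring of Laurent polynomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
The actions of the first kind are exponentially mixing by Theorem \ref{gs}. For those of the second kind, \eqref{mixing} is the decay of matrix coefficients \cite{KS94,KM99}. It applies because each simple factor of $G$ has a spectral gap on $L^2(G/\Gamma)$ (see \cite[Theorem 6.1]{Ram13a}), and it passes from smooth to H\"older functions by smoothing.

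Let $\mathcal Z$ be the closure of the smooth $2$-coboundaries in the $C^1$ norm. Its elements are cocycles of mean zero. So if one of them is cohomologous to a constant, that constant is zero. Suppose that every $\omega\in\mathcal Z$ has a $C^1$ primitive. The pairs $(\eta,\omega)$ with $\eta$ of class $C^1$, $\omega\in\mathcal Z$ and $\di\eta=\omega$ form a Banach space, which then projects onto $\mathcal Z$. The open mapping theorem provides a constant $C_0$ that contradicts Theorem \ref{C}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{moduli}}\label{appendix}

For a finite set $S$ of good primes with distinct norms, write $w(S)=\log q_S$ and $r(S)=\log|M_S|$. Let $\zeta_N$ denote a primitive $N$-th root of unity.

\subsection{A supply of primes}

Consider the countably many pairs $(x,N)$ such that $x\in K^\times$ is not an $N$-th power in $K(\zeta_N)$. Let $\mathcal C(x,N)$ be the set of good primes modulo which $x$ is a unit but not an $N$-th power. With finitely many exceptions, it contains every good prime that splits completely in $K(\zeta_N)$ but not in $K(\zeta_N,x^{1/N})$. By Chebotarev's theorem, these primes have positive natural density.

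List the pairs in a sequence $(x_i,N_i)$ in which each occurs infinitely often. For every rational prime $p\in(2^{i-1},2^i]$ that is the norm of a good prime, select one good prime of norm $p$, and take it from $\mathcal C(x_i,N_i)$ when possible. Let $\PP_k$ be the set of selected primes of norm at most $k$. At most $n$ primes lie over each $p$. So the prime ideal theorem and Chebotarev's theorem give
\begin{equation}\label{dense}
\liminf_{k\to\infty}\frac{w(\PP_k)}k>0,\qquad\limsup_{k\to\infty}\frac{w(\PP_k\cap\mathcal C(x,N))}k>0\quad\text{for every pair }(x,N).
\end{equation}

We also have
\begin{equation}\label{small}
r(\PP_k)\leq d\,\log\operatorname{lcm}\{p-1:p\leq k\}=o(k).
\end{equation}
To see the last estimate, fix an integer $J$. Primes $l\leq\sqrt k$, with their multiplicities, contribute $O(\sqrt k\log k)$ to the logarithm of the least common multiple. Larger primes occur at most once, and those up to $k/J$ contribute $O(k/J)$. If $l>k/J$ divides some $p-1$ with $p\leq k$, then $jl+1$ is prime for some $j<J$. By Brun's sieve \cite{HR74}, there are $O_J(k/\log^2k)$ such primes $l\leq k$. Since $J$ is arbitrary, \eqref{small} follows.

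\subsection{Properties (a) and (b)}

Put $F(S)=\delta\,w(S)-r(S)$. Among the subsets of $\PP_k$ that maximize $F$, let $S_k$ be one of largest cardinality. The inequality $F(S_k)\geq F(S_k\setminus S)$ is exactly property (b).

Let $\La_S$ be the kernel of $\La\to M_S$. Then $\La_{S\cup S'}=\La_S\cap\La_{S'}$ and $\La_{S\cap S'}\supset\La_S+\La_{S'}$. It follows that
\[
r(S\cup S')+r(S\cap S')\leq r(S)+r(S'),
\]
and therefore
\[
F(S_k\cup S_{k+1})\geq F(S_{k+1})+F(S_k)-F(S_k\cap S_{k+1})\geq F(S_{k+1}).
\]
By the choice of $S_{k+1}$, this forces $S_k\subset S_{k+1}$.

The inequality $F(S_k)\geq F(\PP_k)$ and \eqref{small} give $w(\PP_k\setminus S_k)=o(k)$. Together with \eqref{dense} and \eqref{small}, this proves (a). It also shows that $S_\infty=\bigcup_kS_k$ contains infinitely many primes from each $\mathcal C(x,N)$.

\subsection{Property (c)}

If one of $\xi_1,\xi_2$ is zero, then \eqref{cong} puts the other in $\qq_k$, which is impossible for large $k$. Assume that both are non-zero. Let $E$ be the finitely generated group of elements of $K^\times$ that are units at every prime not dividing $\xi_1\xi_2$. We need Chevalley's theorem \cite{Che51} with the primes taken from $S_\infty$.

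\begin{lemma}\label{chevalley}
For each $m\geq1$ there is a finite set $S\subset S_\infty$, consisting of primes that do not divide $\xi_1\xi_2$, such that every $x\in E$ with $x\equiv1\pmod{\qq_S}$ is an $m$-th power in $E$.
\end{lemma}

\begin{proof}
Let $w_K$ be the number of roots of unity in $K$. We first recall a fact from Kummer theory (see \cite{Sch77}): if $x\in K^\times$ and $x=y^N$ with $y\in K(\zeta_N)$, then $x^{w_K}$ is an $N$-th power in $K$. Indeed, let $\tau$ be an element of the abelian group $\mathrm{Gal}(K(\zeta_N)/K)$, and write $\tau\zeta_N=\zeta_N^{k_\tau}$. The element $y^{k_\tau}/\tau(y)$ is Galois-invariant, and its $N$-th power is $x^{k_\tau-1}$. The greatest common divisor of $N$ and all the $k_\tau-1$ is the number of $N$-th roots of unity in $K$, which divides $w_K$.

Choose $\pp_0\in S_\infty$ not dividing $w_K\xi_1\xi_2$, and let $p_0$ be its norm. Put $m'=m(p_0-1)$ and $N=w_Km'$. For each of the finitely many classes $xE^N$ in $E/E^N$ whose elements are not $N$-th powers in $K(\zeta_N)$, choose a prime in $S_\infty\cap\mathcal C(x,N)$ that does not divide $\xi_1\xi_2$. Let $S$ consist of these primes and $\pp_0$.

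If $x\in E$ and $x\equiv1\pmod{\qq_S}$, then $x$ lies in none of those classes. So $x^{w_K}=y^N$ for some $y\in K^\times$, and necessarily $y\in E$. Thus $x=\zeta y^{m'}$ with $\zeta$ a root of unity in $K$. Reduction modulo $\pp_0$ gives $\zeta\equiv1$, and hence $\zeta=1$.
\end{proof}

Put $\beta=\xi_2/\xi_1\in E$. Fix $m$, let $k$ be so large that $S_k$ contains the set $S$ of Lemma \ref{chevalley}, and suppose that $b=\ep(\la)\bmod\qq_k$ satisfies \eqref{cong}. Then
\[
\ep(\la)/\beta\in E^m.
\]
We now choose $m$, using the fact that finitely generated abelian groups are residually finite.

If $\beta\notin\ep(\La)$, choose $m$ with $\beta\notin\ep(\La)E^m$. Then no such $b$ exists.

If $\beta=\ep(\la_0)$, let $m_0$ be the product of the numbers $p-1$ over the good primes dividing $\xi_1$. Choose $m$ with $\ep(\La)\cap E^m\subset\ep(m_0\La)$. Then $\la-\la_0\in m_0\La$, so $\ep(\la)\equiv\ep(\la_0)$ modulo each good prime dividing $\xi_1$. The same congruence holds modulo the other primes of $S_k$, by \eqref{cong}. So $b\equiv\ep(\la_0)\pmod{\qq_k}$. This proves (c), and completes the proof of Lemma \ref{moduli}. \qed

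\end{document}
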